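\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\PP{{\bf P}}
\def\HH{{\bf H}}
\def\OO{{\cal O}}
\def\coker{{\rm coker}\,}
\newcommand{\st}[2]{\vskip 0.1in\noindent{\bf #1} {\it #2}\vskip 0.1in}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\Box$\vskip 0.1in}

\begin{document}

\begin{center}
{\LARGE The Inverse Problem for Higher Genus\\[4pt] Symplectic Invariants in Dimension Six}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

This paper takes up a problem raised by Ruan and Tian in \cite{RT}. They defined GW-invariants of every genus for semi-positive symplectic manifolds, showed that the generating function obeys the string and dilaton equations, and asked for all the equations which it obeys. For projective manifolds there are further equations, the Virasoro constraints, whose proof has recently been announced \cite{V}. But to know that a list of constraints is complete, one has to solve the inverse problem: given numbers which satisfy them, find a closed symplectic manifold with those invariants. We solve this problem in dimension six for the classes on which $c_1$ vanishes, in all genera and up to any given area.

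Let $V$ be a closed symplectic 6-manifold. It is automatically semi-positive. The space of unmarked curves in a class $A\neq 0$ has virtual dimension $2c_1(A)$, whatever the genus. If $c_1(A)<0$, all invariants in the class $A$ vanish. If $c_1(A)=0$, we call $A$ a {\it Calabi-Yau class}. Such a class has one rational invariant $GW_{A,g}$ in each genus. When $b_1(V)=0$, its descendant invariants are recovered from these by the string, dilaton and divisor equations. The {\it BPS numbers} $n_{A,g}$ of Gopakumar and Vafa are defined by
\begin{equation}\label{gv}
GW(V):=\sum_{A,g}GW_{A,g}\,t^{2g-2}q^A
=\sum_{A,g}n_{A,g}\sum_{l\geq 1}\frac1l\Big(2\sin\frac{lt}{2}\Big)^{2g-2}q^{lA},
\end{equation}
where $A$ runs over the nonzero Calabi-Yau classes. Two constraints are known. Ionel and Parker \cite{IP2} proved that the $n_{A,g}$ are integers. Doan, Ionel and Walpuski \cite{DIW} proved that for fixed $A$ only finitely many of them are nonzero.

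We show that there is no other constraint involving finitely many classes, even if the classical invariants of $V$ are taken into account. Fix $r\geq 1$, put $\Gamma=\Z^r$, and fix a homomorphism $a:\Gamma\to\R$. A {\it table} is a finitely supported integer valued function on the set of pairs $(\beta,g)$ with $\beta\in\Gamma$, $a(\beta)>0$ and $g\geq 0$. In Section 2 we write down a sequence $X_1,X_2,\dots$ of smooth complete intersection threefolds in a product of projective spaces, depending only on $r$. Each $X_d$ is simply connected, has ample canonical bundle and $b_2=r+1$, and its lattice of Calabi-Yau classes is $\Gamma$. Its K\"ahler forms have no nonzero invariants in nonzero classes. We call two symplectic forms {\it formally equivalent} if they are cohomologous and their tamed almost complex structures are homotopic.

\st{Theorem A (Theorem 5.2).}{Let $n^1,\dots,n^m$ be tables supported in $\{a\leq E\}$. For every sufficiently large $d$, the manifold $X_d$ has a K\"ahler form $\omega_0$ with $[\omega_0]|_\Gamma=a$, and symplectic forms $\omega_1,\dots,\omega_m$ formally equivalent to $\omega_0$, such that
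$$n_{\beta,g}(X_d,\omega_j)=n^j(\beta,g)\qquad\mbox{for all $g\geq 0$ and all $\beta\in\Gamma$ with $0<a(\beta)\leq E$}.$$
All invariants of $\omega_j$ in classes outside $\Gamma$ vanish.}

The construction controls the invariants above the area $E$ as well. Ionel and Parker introduced universal series $GW^{elem}_g(q,t)$, the contribution of one ``elementary'' curve of genus $g$ with all its multiple covers. They proved integrality by expanding $GW(V)$ in these series. Every finite expansion with nonnegative coefficients occurs exactly.

\st{Theorem B (Theorem 5.3).}{Let $e^1,\dots,e^m$ be tables with nonnegative entries. For every sufficiently large $d$ there are symplectic forms $\omega_1,\dots,\omega_m$ on $X_d$, formally equivalent to one K\"ahler form, such that
$$GW(X_d,\omega_j)=\sum_{\beta,g}e^j(\beta,g)\,GW^{elem}_g(q^\beta,t).$$}

Theorem A answers the question of Ruan and Tian for Calabi-Yau classes: there are no more equations.

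\st{Corollary C (Corollary 6.1).}{Fix finitely many pairs $(\beta,g)$ with $a(\beta)>0$, and a bound $k$. For large $d$, no nonzero polynomial of degree at most $k$ in the corresponding invariants $GW_{\beta,g}$ vanishes on all symplectic forms in the formal equivalence class of a suitable K\"ahler form on $X_d$.}

Thus there is no universal polynomial relation among these invariants, even with coefficients that depend arbitrarily on the smooth manifold, the almost complex structure and the symplectic class.

The invariants were first applied to distinguish symplectic forms on a fixed 6-manifold. Ruan \cite{R} did this with genus zero. Ruan and Tian \cite{RT} did it with genus one, and Ionel and Parker \cite{IP1} used genus one to distinguish formally equivalent forms. We find that every genus carries new information.

\st{Corollary D (Corollary 6.2).}{For every $g$ and all large $d$, there is a symplectic form on $X_d$, formally equivalent to a K\"ahler form, whose invariants agree with those of the K\"ahler form in all genera less than $g$ and differ from them in genus $g$.}

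These results have the following limits. The degree $d$ depends on the tables. The manifolds $X_d$ have $c_1\neq 0$, so we do not solve the inverse problem among manifolds with $c_1=0$. We say nothing about classes with $c_1(A)>0$, where the composition law imposes real constraints. In particular we do not settle Conjecture 6.4 of \cite{RT}.

The proof starts from a curve of genus $g$ whose area has been shrunk to zero. We construct a neighborhood of it with an {\it exact} 2-form which is symplectic off the curve and has convex boundary. This can be done for every genus and either sign of the curve. Exactness has two uses. It lets us attach Weinstein handles, and so impose arbitrary homology relations among curves of different genera. It also excludes, by Stokes' theorem, every holomorphic curve that we did not put in. The curves receive positive area only at the last step, by Thurston's trick.

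Much of the material is borrowed. The almost complex structure in Lemma 3.1 is a linear version of the one found by Lee \cite{Le}. Its sign was computed by Lee and Parker \cite{LP}, and it underlies the elementary curves of \cite{IP2}. The convexity of that model is akin to McDuff's examples in \cite{M}. The model in Lemma 3.2 perturbs the Eells-Salamon structure \cite{ES} on the twistor space of $\R^4$; compare \cite{FP}. To give different domains the same contact boundary we use Lazarev's stacking construction \cite{La}, which rests on \cite{BEM} and \cite{CMP}. The idea of closing up a Stein domain inside a projective manifold is due to Lisca and Mati\'c \cite{LM}. A formal counterpart of our result is Pardon's theorem \cite{Pa} that local curves freely generate a Grothendieck ring of curves in complex threefolds. The threefolds there need not be compact or symplectic.

Section 2 defines the local models and states the two main technical results, Proposition 2.3 and Theorem 2.4. They are proved in Sections 3 and 4. Section 5 contains Theorems A and B, and Section 6 contains the applications.

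\section{Convex models and their invariants}

Let $(\Sigma,j)$ be a closed connected Riemann surface of genus $g$ with a metric. Let $\pi:N\to\Sigma$ be a Hermitian vector bundle of rank two and degree $2g-2$, with complex structure $i$ and a real linear connection $\nabla$. We write a tangent vector at $v\in N$ as $\xi=(h,w)$, where $h\in T\Sigma$ is its horizontal part and $w\in N$ its vertical part. Let ${\cal E}=(0,v)$ be the Euler vector field.

\st{Definition 2.1.}{A convex model of genus $g$ consists of $(\Sigma,N,\nabla)$, an almost complex structure on the total space $N$ of the form
$$J(h,w)=(jh,\ iw+B(v)h)$$
with $B(v)h$ real bilinear in $(v,h)$, and a closed 2-form $\sigma$ on $N$, such that $L_{\cal E}\sigma=2\sigma$ and, for some $c>0$,
\begin{equation}\label{pos}
\sigma(\xi,J\xi)\geq c\,\big(|w|^2+|v|^2|h|^2\big).
\end{equation}
The zero section is called the core. We denote the unit disc bundle, and also the model itself, by $U$.}

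The 1-form $\frac12\iota_{\cal E}\sigma$ is a primitive of $\sigma$. Off the core, $\sigma$ tames $J$, so it is symplectic there, and $\frac12{\cal E}$ is a Liouville field pointing out of $U$. Also $c_1(TN,J)=0$, because $\deg N=2g-2$.

If $\rho:C\to\Sigma$ is holomorphic, a section $v$ of $\rho^*N$ is a $J$-holomorphic map exactly when $(\rho^*D)v=0$, where
$$Dv=\nabla v+i\,\nabla v\circ j-iB(v).$$
This is a real linear Cauchy-Riemann operator of index zero. Since the equation is linear, $D$ is the normal operator of the core.

\st{Lemma 2.2.}{For every nonconstant holomorphic map $\rho:C\to\Sigma$ from a closed connected nodal curve, $\rho^*D$ is injective.}

\pf An element $v$ of the kernel is a $J$-holomorphic map $C\to N$, and $\int_Cv^*\sigma=0$ as $\sigma$ is exact. By (\ref{pos}), $v$ vanishes on the components where $\rho$ is nonconstant, and is constant on the others. Since $C$ is connected, $v=0$. \qed

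In particular $D$ is invertible. The {\it sign} $\epsilon(U)=\pm1$ of the model is the mod 2 spectral flow from $D$ to an invertible complex linear operator. It is the sign with which the core is counted.

Suppose that a closed symplectic 6-manifold has a tamed almost complex structure which agrees with $J$ near an embedded copy of the core. By Lemma 2.2, Zinger's comparison theorem \cite[Theorem 1.2]{Z} applies. It says that the stable maps to the core form a union of components of the moduli space, that the cokernels of the operators $\rho^*D$ form an oriented orbibundle over them, and that their contribution to the invariants is its Euler number. So the contribution depends only on the model. We record it in the series
$$Z_U(q,t)=\sum_{k\geq1,\ g'\geq0}\Big\langle e(\coker D),[\overline{\cal M}_{g'}(\Sigma,k)]^{vir}\Big\rangle\,t^{2g'-2}q^k .$$
The degree one term was computed by Pandharipande \cite{P}, and for real linear operators by Zinger \cite[Section 1.2]{Z}:
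\begin{equation}\label{degone}
Z_U(q,t)=\epsilon(U)\Big(2\sin\frac t2\Big)^{2g-2}q+O(q^2).
\end{equation}

\st{Proposition 2.3.}{For every $g\geq0$ there are convex models of genus $g$ with sign $+1$ and with sign $-1$. There is also one with $Z_U=GW_g^{elem}$.}

This is proved in Section 3.

Next we define the closed manifolds. Let
$$P=(\PP^1)^r\times\PP^{8\cdot2^r-1},\qquad \OO(1)=\OO(1,\dots,1),\qquad p=\dim_\C P-3 .$$
Let $X_d\subset P$, for $d\geq 1$, be the zero set of a transverse section of
$${\cal V}_d=\big(K_P^{-1}\oplus\OO^{\oplus(p-1)}\big)\otimes\OO(d).$$
Transverse sections form a connected set, so the choice does not affect the diffeomorphism type. By the Lefschetz theorem, $X_d$ is simply connected and $H_2(X_d;\Z)=H_2(P;\Z)$. By adjunction, $K_{X_d}=\OO(pd)$. The Calabi-Yau classes are therefore those on which $\OO(1)$ has degree zero. Projection to $(\PP^1)^r$ identifies this lattice with $H_2((\PP^1)^r;\Z)=\Gamma$.

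A {\it configuration} is a finite list of pairs $(U_k,\beta_k)$, where $U_k$ is a convex model and $\beta_k\in\Gamma$ satisfies $a(\beta_k)>0$. Repetitions are allowed.

\st{Theorem 2.4.}{Let ${\cal S}_1,\dots,{\cal S}_m$ be configurations. For every sufficiently large $d$, the manifold $X_d$ has a K\"ahler form $\omega_0$ with $[\omega_0]|_\Gamma=a$, and symplectic forms $\omega_1,\dots,\omega_m$ formally equivalent to it, such that
\begin{equation}\label{sum}
GW(X_d,\omega_j)=\sum_{(U,\beta)\in{\cal S}_j}Z_U(q^\beta,t).
\end{equation}
More precisely, $\omega_j$ tames an almost complex structure with the following properties. The cores of ${\cal S}_j$ are disjointly embedded in their assigned classes, with their model structures near them. Every nonconstant stable map in a class $A$ with $c_1(A)\geq0$ has its image in one core.}

This is proved in Section 4.

\section{Construction of the models}

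We use the following standard rule for signs. Let $D_s=D_0+sR$ be real linear Cauchy-Riemann operators of index zero, and suppose that $R$ induces an isomorphism $\ker D_0\to\coker D_0$. Then $D_s$ is invertible for small $s>0$, and its sign is the sign of this isomorphism with respect to the canonical orientation of $\det D_0$. If $D_0$ is complex linear, the canonical orientation is the complex one.

\st{Lemma 3.1.}{Let $L_1,L_2$ be theta characteristics on $\Sigma$. Then $N=L_1\oplus L_2$ underlies a convex model of sign $(-1)^{h^0(L_1)+h^0(L_2)}$, whose operator $D$ respects the splitting.}

\pf Give $L_k$ the metric for which $L_k^2\cong K_\Sigma$ is an isometry, and let $\nabla$ be the Chern connection. Near a given point choose a holomorphic coordinate $z$ with $|dz|=1+O(|z|^2)$, and holomorphic frames $e_k$ with $e_k^2=dz$. Let $v_1,v_2$ be the fiber coordinates. Over $z=0$ the frames are unitary, and the splitting $\xi=(h,w)$ is the coordinate splitting. Define
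$$J_s(h,w)=(ih,\ iw-s\,\bar h\bar v),\qquad J=J_1 .$$
This does not depend on the choices, since the metric identifies $\overline{T\Sigma}\otimes\overline{L_k}$ with $L_k$. It satisfies $J_s^2=-1$ because $\bar h\bar v$ is conjugate linear in $h$.

There are two natural 1-forms on $N$, both homogeneous of degree two along the fibers:
$$\lambda_0=\tfrac12\,{\rm Im}\langle v,\nabla v\rangle,\qquad \theta=\tfrac12(v_1^2+v_2^2)\,dz .$$
Here $\langle\ ,\ \rangle$ is conjugate linear in the first variable. For a function $\kappa$ on $\Sigma$ given by the curvature,
$$d\lambda_0(\xi,\xi')={\rm Im}\langle w,w'\rangle+\kappa|v|^2\,{\rm Im}(\bar hh').$$
Hence
$$d\lambda_0(\xi,J\xi)\geq|w|^2-|w||v||h|-|\kappa||v|^2|h|^2\geq\tfrac12|w|^2-(\tfrac12+|\kappa|)|v|^2|h|^2 .$$
On the other hand,
\begin{equation}\label{theta}
d\theta(\xi,J_s\xi)=\sum_kv_k\big(w_k\cdot ih-(iw_k-s\bar h\bar v_k)h\big)=s|v|^2|h|^2 .
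\end{equation}
So $\sigma=d\lambda_0+T\,{\rm Re}\,d\theta$ satisfies (\ref{pos}) with $c=\frac12$, if $T=1+\max|\kappa|$.

The operator belonging to $J_s$ is $D_s=2\bar\partial+sR$, where $(Rv)(h)=i\bar h\bar v$. It respects the splitting. By (\ref{theta}) and Stokes' theorem it is injective for every $s>0$, so its sign does not depend on $s>0$. For $v\in H^0(N)$, the Serre pairing of $v$ with $Rv$ is a fixed nonzero multiple of $\int|v|^2$. Thus $R$ induces a conjugate linear isomorphism $H^0(N)\to H^1(N)$. Its sign is $(-1)^{h^0(N)}$. \qed

The sphere has only an even theta characteristic, so it needs a different construction.

\st{Lemma 3.2.}{There are convex models of genus zero of both signs.}

\pf Let $\HH$ be the quaternions, with their real inner product, and let $\Sigma$ be the sphere of unit imaginary quaternions. A tangent vector $h$ at $I\in\Sigma$ is an imaginary quaternion which anticommutes with $I$. Put $jh=-Ih$. Let $N=\Sigma\times\HH$, with the trivial connection, and with left multiplication by $I$ as the complex structure over $I$. The product $(h,u)\mapsto hu$ is conjugate linear in each variable. It gives an isomorphism $\overline{T\Sigma}\otimes\overline N\cong N$. So $-4-\deg N=\deg N$, and $\deg N=-2$.

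Let $S$ be either the identity or ${\rm diag}(-1,2,2,2)$, acting on $\HH=\R^4$. In both cases the trace of $S$ on any 2-plane is at least $1$. Define
$$J_s(h,w)=(-Ih,\ Iw+s\,hSv),\qquad \sigma=d\langle ISv,dv\rangle .$$
Then $J_s^2=-1$ and $L_{\cal E}\sigma=2\sigma$. We have
$$\sigma(\xi,\xi')=\langle hSv+ISw,w'\rangle-\langle h'Sv+ISw',w\rangle .$$
For $\xi'=J_s\xi$ the terms $\langle hSv,Iw\rangle$ and $\langle IhSv,w\rangle$ cancel. Since $\|S\|\leq2$, we obtain
\begin{equation}\label{tw}
\sigma(\xi,J_s\xi)\geq\langle Sw,w\rangle+\langle SIw,Iw\rangle+s|h|^2|Sv|^2-4s|w||h||Sv| .
\end{equation}
The first two terms add up to at least $|w|^2$, and $|Sv|\geq|v|$. So (\ref{pos}) holds for small $s>0$.

It remains to compare the signs for the two choices of $S$. The operator is $D_s=I\circ Q_s$, where
$$(Q_sv)(h)=dv(jh)-I\,dv(h)-s\,hSv .$$
The operator $Q_0$ does not depend on $S$. By (\ref{tw}) with $s=0$ and Stokes' theorem, its kernel is the space $\HH$ of constant sections. Its cokernel therefore also has real dimension four.

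For $u\in\HH$ let $\alpha_u$ be the exact $\HH$-valued 1-form $d(Iu)$, so that $\alpha_u(h)=hu$. It satisfies $\alpha_u\circ j=-I\alpha_u$. For any section $v$ we get, pointwise,
$$\langle Q_0v,\alpha_u\rangle=-\langle dv,\alpha_u\circ j\rangle+\langle dv,I\alpha_u\rangle=-2\langle dv,\alpha_u\circ j\rangle .$$
The right side times the area form is $\pm2\langle dv\wedge\alpha_u\rangle$, which is exact. So the forms $\alpha_u$ are orthogonal to the image of $Q_0$, and $u\mapsto\alpha_u$ identifies $\HH$ with $\coker Q_0$. The map $\ker Q_0\to\coker Q_0$ induced by the perturbation is then $-S$. The two choices of $S$ have determinants of opposite signs, so the two models have opposite signs. \qed

\noindent{\bf Proof of Proposition 2.3: } A curve of genus $g\geq1$ has both even and odd theta characteristics. So Lemmas 3.1 and 3.2 give both signs in every genus.

Now take $L_1=L_2$ in Lemma 3.1. The normal operator has the form $D'\oplus D'$. All its pullbacks are injective by Lemma 2.2. By (\ref{pos}) and Stokes' theorem, every nonconstant closed $J$-holomorphic curve in $U$ lies in the core. These are the conditions defining an elementary cluster in \cite[Definition 3.1]{IP2}. By Section 3 of that paper, its contribution is $GW_g^{elem}$. \qed

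\section{Proof of Theorem 2.4}

We use \cite{CE} for Weinstein and Stein manifolds. Liouville cobordisms are glued along a contactomorphism in the usual way: one rescales one of the forms and inserts a piece of the symplectization.

\st{Definition 4.1.}{A Liouville domain with cores is a compact 6-manifold $W$ with a 1-form $\lambda$ and finitely many disjoint closed surfaces in its interior, called cores, with the following properties. A neighborhood of each core is identified with a neighborhood of the core of a convex model, and there $d\lambda$ is a positive constant multiple of $\sigma$. Off the cores $d\lambda$ is symplectic. The Liouville field points outwards along $\partial W$.}

Such a domain has almost complex structures which are the model ones near the cores and are tamed by $d\lambda$ off the cores. They are all homotopic, so $c_1(W)$ is defined.

Let $H$ be the boundary connected sum of $r$ copies of $S^2\times D^4$, with $H_2(H;\Z)=\Gamma$. Viewing each summand as a domain in $T^*S^2\times\C$, we give $H$ a Weinstein structure with $c_1=0$. We say that a Liouville domain with cores $W$ {\it carries} a configuration $\{(U_k,\beta_k)\}$ if its cores are those of the $U_k$, if $c_1(W)=0$, and if it is given an orientation preserving diffeomorphism to $H$ under which the $k$-th core represents $\beta_k$.

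\st{Lemma 4.2.}{Every configuration is carried by a Liouville domain with cores.}

\pf Join each $U_k$ to $H$ by a Weinstein 1-handle. Attach Weinstein 2-handles along isotropic circles in the $\partial U_k$ which represent the standard generators of the fundamental groups of the cores. Call the result $W'$. It is homotopy equivalent to a wedge of 2-spheres, and
$$H_2(W';\Z)=\Gamma\oplus\bigoplus_k\Z A_k ,$$
where $A_k$ is the class of the $k$-th core. Hence $c_1(W')=0$. Since $W'$ is built from smooth handles of index at most two, $\partial W'$ is simply connected and $\pi_2(\partial W')=H_2(W';\Z)$.

Represent $A_k-\beta_k$ by a map $S^2\to\partial W'$. The pullback of the contact distribution is a trivial complex bundle, and so is $TS^2\otimes\C$. By Gromov's h-principle the map is homotopic to a Legendrian immersion. Generic Legendrian surfaces in a contact 5-manifold are embedded and pairwise disjoint. Attach Weinstein 3-handles along these spheres, and call the result $W$.

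Both $W$ and $\partial W$ are simply connected, and $c_1(W)=0$. We have $A_k=\beta_k$ in $H_2(W;\Z)$, and the inclusion $H\subset W$ is an isomorphism on homology. Push $H$ into the interior of $W$. Its complement is simply connected, because $H$ is a neighborhood of a 2-complex. So the complement is a simply connected h-cobordism of dimension six, and it is a product by Smale's theorem. This gives the diffeomorphism $W\cong H$. \qed

The contact boundaries of these domains depend on the configuration. We make them equal with three known results.

\begin{itemize}
\item[(a)] Overtwisted contact structures on a closed manifold are isotopic if they are homotopic as almost contact structures \cite{BEM}.
\item[(b)] Every closed contact manifold of dimension at least five is the positive end of a smoothly trivial Weinstein cobordism with overtwisted negative end (\cite{CMP}; see also \cite[Section 1.2]{La}).
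\item[(c)] Let $B_0,\dots,B_m$ be smoothly trivial Weinstein cobordisms of dimension at least six with the same negative end $Y$. Then there are smoothly trivial Weinstein cobordisms $C_j$ with $\partial_-C_j=\partial_+B_j$, such that the cobordisms $B_j\cup C_j$ are all Weinstein homotopic \cite[Theorem 1.1]{La}.
\end{itemize}

In (c), the common cobordism is obtained by making the attaching spheres of the different $B_j$ disjoint and attaching all the handles to $Y\times[0,1]$. So the identifications among the $B_j\cup C_j$ can be taken to be the identity on $Y$. By Gray's theorem they can be taken to be contactomorphisms on the positive ends.

\st{Lemma 4.3.}{Let ${\cal S}_0$ be the empty configuration. There are Liouville domains with cores $\widehat W_0,\dots,\widehat W_m$ carrying ${\cal S}_0,\dots,{\cal S}_m$, with $\widehat W_0$ Weinstein, and diffeomorphisms $\widehat W_0\to\widehat W_j$ which induce the identity of $\Gamma$ and restrict to contactomorphisms of the boundaries.}

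\pf Let $W_0=H$, and let $W_j$ be given by Lemma 4.2 for $j\geq1$. Let $B_j$ be the cobordism provided by (b) for $\partial W_j$. Since $B_j$ is smoothly a collar, there is a diffeomorphism
\begin{equation}\label{collar}
W_j\cong H\cup_{\partial H}B_j
\end{equation}
which is the identity on $\partial W_j=\partial_+B_j$ and respects $\Gamma$. It is not required to be symplectic. It gives $\partial H=\partial_-B_j$ an overtwisted contact structure with $c_1=0$, inducing the boundary orientation.

Almost contact structures on $\partial H$ are sections of a bundle with fiber $SO(5)/U(2)=\C\PP^3$. The only nonzero homotopy group of this fiber in degrees at most six is $\pi_2=\Z$. As $H^2(\partial H;\Z)$ has no torsion, the homotopy class of a section is determined by $c_1$. By (a), after changing the gluing maps in (\ref{collar}) by isotopies, all these contact structures on $\partial H$ coincide.

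Apply (c), and put $\widehat W_j=W_j\cup C_j$. It carries ${\cal S}_j$, because $C_j$ is smoothly a collar. By (\ref{collar}), $\widehat W_j\cong H\cup(B_j\cup C_j)$. The identification of $B_0\cup C_0$ with $B_j\cup C_j$ extends over $H$ by the identity. \qed

We now place $\widehat W_0$ in $X_d$. Let $x^I$, for $I\in\{0,1\}^r$, be the monomials of multidegree $(1,\dots,1)$ on $(\PP^1)^r$. Label the coordinates of the last factor of $P$ as $y_{I,l}$ with $0\leq l\leq7$. Put
$$s=\sum_Ix^Iy_{I,0}\in H^0(P,\OO(1)),\qquad \Delta=\{s=0\},\qquad P^\circ=P\setminus\Delta .$$
Then $P^\circ$ is affine. For the product of the Fubini-Study metrics, $\varphi=-\log|s|^2$ is an exhausting strictly plurisubharmonic function on $P^\circ$. The form $dd^c\varphi$, with the sign convention that makes it positive, extends to a K\"ahler form $\omega_P$ on $P$.

\st{Lemma 4.4.}{Let $W$ be a Weinstein domain with $c_1=0$, identified smoothly with $H$. For every sufficiently large $d$, there are a choice of $X_d$, a domain $W^*$ Weinstein homotopic to $W$, and a symplectic embedding $W^*\to(X_d\setminus\Delta,\omega_P)$ which induces the identity of $\Gamma$.}

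\pf By the Stein existence theorem \cite[Chapter 13]{CE}, after a Weinstein homotopy $W$ is a Stein domain, with form $dd^c\psi$ for a strictly plurisubharmonic function $\psi$. Its interior $M$ is a Stein manifold on which $\psi$ is bounded. Let $W^*\subset M$ be a regular sublevel set of $\psi$ containing all the critical points. The classical facts about Stein manifolds used below can be found in \cite{F}.

\vskip 0.05in
{\it Step 1: a proper holomorphic embedding $M\to P^\circ$.}
The manifold $M$ is homotopy equivalent to a wedge of $r$ two-spheres. By Grauert's Oka principle there is a holomorphic map $u:M\to(\PP^1)^r$ inducing the identity of $\Gamma$. The sections $x^I$ generate $L=u^*\OO(1,\dots,1)$. By Cartan's Theorem B there are sections $b_I$ of $L^{-1}$ with $\sum x^Ib_I=1$. Let $(z_1,\dots,z_7):M\to\C^7$ be a proper holomorphic embedding, and put $z_0=1$. Map $M$ to $P$ by $u$ and by $y_{I,l}=z_lb_I$. The image lies in $P^\circ$. The regular function $s^{-1}\sum_Ix^Iy_{I,l}$ on $P^\circ$ pulls back to $z_l$. So the map is a proper embedding, and we regard $M$ as a submanifold of $P^\circ$.

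\vskip 0.05in
{\it Step 2: $W^*$ embeds symplectically in $(M,\omega_P)$.}
The function $\varphi|_M$ is exhausting. For a large constant $C$, let $\varphi'$ be a regularized maximum of $\psi$ and $\varphi-C$. It is strictly plurisubharmonic, equals $\psi$ near $W^*$, and equals $\varphi-C$ outside a compact set. The forms on the segment from $dd^c\varphi'$ to $dd^c\varphi$ are K\"ahler, and $d^c(\varphi'-\varphi)$ has compact support. Moser's argument gives the embedding, and it is isotopic to the inclusion. Fix a compact domain $K\subset M$ containing its image in the interior.

\vskip 0.05in
{\it Step 3: algebraic approximation.}
The normal bundle of $M$ has rank $p$. Since $c_1(M)=0$, it has the same first Chern class as ${\cal V}_0=K_P^{-1}\oplus\OO^{\oplus(p-1)}$. The two bundles are therefore isomorphic over $M$ topologically, and so holomorphically by the Oka-Grauert principle. An isomorphism is a section of ${\cal V}_0\otimes{\cal I}/{\cal I}^2$, where ${\cal I}$ is the ideal sheaf of $M$. By Theorem B it lifts to a holomorphic section $f$ of ${\cal V}_0$ on $P^\circ$ which vanishes on $M$ and is transverse to zero along $M$. The other zeros of $f$ play no role.

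Since $P^\circ$ is affine, $f$ can be approximated uniformly on a compact neighborhood of $K$ by regular sections. Any one regular section has the form $F/s^d$, with $F\in H^0(P,{\cal V}_d)$, for all large $d$. So for a given accuracy and all large $d$, the sections $F$ for which $F/s^d$ approximates $f$ form a nonempty open set. By Bertini's theorem this set contains a transverse section. Let $X_d$ be its zero set.

By the Cauchy estimates and the implicit function theorem, there is a smooth embedding $K\to X_d\setminus\Delta$ as $C^2$-close to the inclusion as we wish. The pullbacks of $d^c\varphi$ by the two maps are then $C^1$-close. If the accuracy is high enough, the Moser flow relating the two symplectic forms exists for unit time on the image of $W^*$. This gives the required embedding. \qed

\noindent{\bf Proof of Theorem 2.4: } Apply Lemma 4.4 to $\widehat W_0$, and write $X=X_d$. By Lemma 4.3 and Gray's theorem, there are diffeomorphisms $W^*\to\widehat W_j$ which respect $\Gamma$ and are contactomorphisms on the boundary. Remove $W^*$ from $X$ and glue in $\widehat W_j$, after scaling its form down and adding a piece of the symplectization. The gluing map extends to a diffeomorphism of the pieces, so the resulting manifold is again $X$.

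We obtain a closed 2-form $\sigma_j$ on $X$ which equals $\omega_P$ outside $W^*$. It is symplectic off the cores of ${\cal S}_j$, and these represent their assigned classes. It is exact on $X\setminus\Delta$. Indeed, $H^1(\partial W^*;\R)=0$, so the primitives on the two sides of $\partial W^*$ can be matched.

Choose an almost complex structure $J_j$ which is the model structure near the cores, is the complex structure of $X$ near $X\cap\Delta$, and is tamed by $\sigma_j$ off the cores. Then $\sigma_j(\xi,J_j\xi)\geq0$ for every $\xi\neq 0$, with equality only if $\xi$ is tangent to a core.

\vskip 0.05in
{\it The symplectic forms.}
Extend $a$ to a class $\tilde a\in H^2(X;\R)=H^2(P;\R)$. Represent it by a closed real $(1,1)$-form $\eta_0$. Since $a$ is positive on each core, $\tilde a$ also has a representative $\eta_j$ which, near each core of ${\cal S}_j$, is the pullback by $\pi$ of a positive area form. Put
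$$\omega_0=\varepsilon^{-1}\omega_P+\eta_0,\qquad\omega_j=\varepsilon^{-1}\sigma_j+\eta_j .$$
On a fixed neighborhood of the cores, $\eta_j(\xi,J_j\xi)$ is a positive multiple of $|h|^2$. By (\ref{pos}), $\omega_j$ tames $J_j$ there for all $\varepsilon>0$. On the compact complement it tames $J_j$ for small $\varepsilon$. Fix $\varepsilon$ so small that this holds for all $j$ and $\omega_0$ is K\"ahler. As $[\omega_P]$ vanishes on $\Gamma$, we have $[\omega_0]|_\Gamma=a$.

\vskip 0.05in
{\it Formal equivalence.}
We have $H^2(W^*,\partial W^*;\Z)=H_4(H;\Z)=0$. Since $\sigma_j-\omega_P$ is supported in $W^*$, it is exact. So $[\omega_j]=[\omega_0]$. Outside $W^*$, both $J_j$ and the complex structure of $X$ are tamed by $\omega_P$, so they are homotopic there. The obstructions to extending the homotopy lie in the groups
$$H^k\big(W^*,\partial W^*;\pi_k(SO(6)/U(3))\big),\qquad k\leq6 .$$
They all vanish, because $SO(6)/U(3)=\C\PP^3$. In particular, for every class $A$,
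\begin{equation}\label{cone}
c_1(J_j)(A)=-pd\,(\Delta\cdot A).
\end{equation}

\vskip 0.05in
{\it The curves.}
Let $C$ be a nonconstant irreducible closed $J_j$-holomorphic curve. Recall that $J_j$ is the complex structure of $X$ near $\Delta$. If $C\subset\Delta$, then $C$ is an algebraic curve, and $\Delta\cdot C>0$ by ampleness. Otherwise $C$ meets $\Delta$ in finitely many points of positive multiplicity. So $\Delta\cdot C\geq0$, with equality only if $C$ misses $\Delta$.

By (\ref{cone}), all nonconstant components of a stable map with $c_1(A)\geq0$ miss $\Delta$. Since $\sigma_j$ is exact on $X\setminus\Delta$, each has $\sigma_j$-area zero, and hence lies in a core. The domain is connected and the cores are disjoint, so the whole image lies in one core. The moduli space in a Calabi-Yau class is thus the disjoint union of the spaces of stable maps to the cores. Formula (\ref{sum}) follows from the definition of $Z_U$. \qed

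\section{Prescribing the BPS numbers}

Write $n^U_{k,g'}$ for the BPS numbers of the series $Z_U$, defined by (\ref{gv}) with $k\geq1$ in place of $A$.

\st{Lemma 5.1.}{Let $U$ be a convex model of genus $g$. The numbers $n^U_{k,g'}$ are integers, and for fixed $k$ only finitely many are nonzero. Moreover $n^U_{1,g}=\epsilon(U)$, and $n^U_{1,g'}=0$ for $g'\neq g$.}

\pf Apply Theorem 2.4 with $r=1$ and the single pair $(U,1)$. It shows that $Z_U$ is the series $GW(V)$ of a closed symplectic 6-manifold. The first assertion then follows from the integrality theorem \cite{IP2} and the finiteness theorem \cite{DIW}, both of which hold for the Calabi-Yau classes of any closed symplectic 6-manifold. The second assertion is (\ref{degone}). \qed

\st{Theorem 5.2.}{Let $n^1,\dots,n^m$ be tables supported in $\{a\leq E\}$. There are configurations ${\cal S}_1,\dots,{\cal S}_m$ for which the forms of Theorem 2.4 satisfy $n_{\beta,g}(X_d,\omega_j)=n^j(\beta,g)$ for all $g$, whenever $0<a(\beta)\leq E$. All their invariants in classes outside $\Gamma$ vanish.}

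\pf By (\ref{gv}) and (\ref{sum}), the BPS numbers of the form belonging to a configuration ${\cal S}$ are
\begin{equation}\label{bps}
n_{\beta,g}({\cal S})=\sum_{(U,\gamma)\in{\cal S}}\ \sum_{k\geq1,\ k\gamma=\beta}n^U_{k,g}.
\end{equation}
Fix a table $n=n^j$. Consider the positive multiples, of area at most $E$, of the classes occurring in its support. They form a finite set $\{\beta_1,\dots,\beta_L\}$, which we order so that $a(\beta_1)\leq\dots\leq a(\beta_L)$.

Start from the empty configuration. Suppose we have a configuration, using only the classes $\beta_1,\dots,\beta_{l-1}$, whose BPS numbers agree with $n$ in these classes. By Lemma 5.1 the differences
$$\delta_g=n(\beta_l,g)-n_{\beta_l,g}({\cal S})$$
are integers, and almost all are zero. For each $g$ with $\delta_g\neq0$, add $|\delta_g|$ pairs $(U,\beta_l)$, where $U$ has genus $g$ and the sign of $\delta_g$. Such models exist by Proposition 2.3. By Lemma 5.1 and (\ref{bps}), the numbers in the class $\beta_l$ are now correct in every genus. The only other classes affected are the higher multiples of $\beta_l$, which have larger area.

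After $L$ steps the numbers are correct in all the classes $\beta_l$. Any other class of area at most $E$ is not a positive multiple of any $\beta_l$. For such a class both $n$ and (\ref{bps}) vanish.

Finally, a class outside $\Gamma$ has $c_1\neq0$. If $c_1>0$, its moduli spaces are empty by Theorem 2.4. If $c_1<0$, its invariants vanish for dimension reasons. \qed

\st{Theorem 5.3.}{Let $e^1,\dots,e^m$ be tables with nonnegative entries. There are configurations for which the forms of Theorem 2.4 satisfy
$$GW(X_d,\omega_j)=\sum_{\beta,g}e^j(\beta,g)\,GW_g^{elem}(q^\beta,t).$$}

\pf Let $U_g$ be the model of Proposition 2.3 with $Z_{U_g}=GW_g^{elem}$. Let ${\cal S}_j$ contain $e^j(\beta,g)$ copies of $(U_g,\beta)$, and use (\ref{sum}). \qed

\section{Universal equations and deformation classes}

\st{Corollary 6.1.}{Let ${\cal F}$ be a finite set of pairs $(\beta,g)$ with $a(\beta)>0$, and let $k\geq1$. For every large $d$ there is a K\"ahler form $\omega_0$ on $X_d$ with the following property. If a complex polynomial of degree at most $k$ in the variables $GW_{\beta,g}$, $(\beta,g)\in{\cal F}$, vanishes for all symplectic forms formally equivalent to $\omega_0$, then it is zero.}

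\pf Apply Theorem 5.2, with $E=\max_{\cal F}a(\beta)$, to all tables supported in ${\cal F}$ with entries in $\{0,\dots,k\}$. By (\ref{gv}), $GW_{\beta,g}$ equals $n_{\beta,g}$ plus a fixed linear combination of the other numbers $n_{\beta/l,g'}$ with $l\geq1$ and $g'\leq g$. For tables supported in ${\cal F}$, the passage from $(n_{\beta,g})_{\cal F}$ to $(GW_{\beta,g})_{\cal F}$ is thus an invertible linear map. A polynomial of degree at most $k$ which vanishes on $\{0,\dots,k\}^{\cal F}$ is zero. \qed

\st{Corollary 6.2.}{Given $m$, every $X_d$ with $d$ large has a K\"ahler form $\omega$ and symplectic forms $\omega^{(0)},\dots,\omega^{(m)}$ formally equivalent to it, with the following properties. All invariants of $\omega^{(g)}$ of genus less than $g$ equal those of $\omega$, and some invariant of genus $g$ does not. No two of these $m+2$ forms are related by deformations and diffeomorphisms.}

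\pf Choose $a$ and $\beta$ with $a(\beta)>0$. Let $\omega^{(g)}$ be the form given by Theorem 2.4 for a single pair $(U,\beta)$ with $U$ of genus $g$. No curve of arithmetic genus less than $g$ maps onto the core. So the invariants of $\omega^{(g)}$ of genus less than $g$ vanish in all nonzero classes. Those of $\omega$ vanish in all nonzero classes and all genera, because $K_{X_d}$ is ample. The invariants in the zero class depend only on the cohomology ring and the Chern classes, so they agree for the two forms. By (\ref{degone}), $GW_{\beta,g}(\omega^{(g)})=\pm1$.

The least genus in which some nonzero class has a nonzero invariant is preserved by deformations and diffeomorphisms. It is $g$ for $\omega^{(g)}$, and there is no such genus for $\omega$. \qed

\end{document}
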